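\documentclass[oneside]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\ka}{\kappa}
\newcommand{\ze}{\zeta}

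\begin{document}

\title[Almost sure GWP of NLS on $\T^4$]{Almost sure global well-posedness of the
energy-critical nonlinear Schr\"odinger equation on $\T^4$ below the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing cubic Schr\"odinger equation on $\T^4$ with Gaussian
random data of infinite energy. The equation is energy-critical, so these data are
supercritical. We prove almost sure global well-posedness for an interval of
regularities below $H^1$, where only local results were available. No invariant
measure is used.

The main step shows that the correlation between a solution and a high-frequency
random wave is almost conserved, with an error polynomial in energy-level norms.
We treat low-frequency potentials by the Galilean shear of Kwak and Kwon. To treat
concentration, we modify the random wave so that it vanishes wherever the solution
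concentrates.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the problem and main results}

We study the long-time behavior of rough random solutions to
\begin{equation}
\begin{cases}
iu_t+\De u=|u|^2u\\
u(0)=u_0
\end{cases}\tag{NLS}\label{NLS}
\end{equation}
on $\T^4=\R^4/(2\pi\Z)^4$, which we equip with the normalized Lebesgue measure.
The scaling-critical Sobolev space is $H^1$, the space of the conserved energy
\[
E(u)=\tfrac12\norm{\nabla u}_{L^2}^2+\tfrac14\norm{u}_{L^4}^4 .
\]
In $H^1$ the problem is globally well-posed \cite{Y1}. Below $H^1$, local solutions
still exist for almost all Gaussian data \cite{Y2,DNY2}. We ask whether they are
global. Their energy is infinite, the Gaussian measure is not invariant, and the
torus has no local smoothing effect.

Let $(g_\xi)_{\xi\in\Z^4}$ be independent standard complex Gaussians. We take
\begin{equation}\label{data}
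u_0=\phi+z_0,\qquad \phi\in H^1,\qquad
z_0=\sum_{\xi\in\Z^4}\sigma_\xi g_\xi e^{i\xi\cdot x},\qquad
|\sigma_\xi|\les\jp{\xi}^{-3+\ka},
\end{equation}
where $\ka>0$ and the $\sigma_\xi$ are deterministic. Almost surely, $z_0\in H^s$
for all $s<1-\ka$. In the model case $\sigma_\xi=\jp\xi^{-3+\ka}$, almost surely
$z_0\notin H^{1-\ka}$. In the following statement, $X^1$ is the critical space of
Herr, Tataru, and Tzvetkov \cite{HTT1}.

\begin{thm}\label{thm:GWP}
Let $0<\ka\le10^{-5}$. Almost surely, the following holds for every $\phi\in H^1$.
There is a unique global solution to \eqref{NLS}, \eqref{data} of the form
\begin{equation}\label{form}
u(t)=e^{-2it\norm{u_0}_{L^2}^2}\big(e^{it\De}z_0+v(t)\big),\qquad
v\in C(\R;H^1)\cap X^1_{\mathrm{loc}},
\end{equation}
and $v$ depends continuously on $\phi$. For all $T<\infty$ and $s<1-\ka$, the finite
energy solutions with data $\phi+P_{\le M}z_0$ converge to $u$ in $C([-T,T];H^s)$ as
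$M\to\infty$.
\end{thm}

Neither $\phi$ nor $z_0$ is assumed to be small. To our knowledge, this is the first
almost sure global well-posedness result below the energy space for an
energy-critical Schr\"odinger equation on a compact manifold.

The free wave $e^{it\De}z_0$ carries infinite energy. Our second result limits how
much of it can pass to $v$.

\begin{thm}\label{thm:growth}
The solution in Theorem \ref{thm:GWP} satisfies
$\norm{v(t)}_{H^1}\le C\jp t^{1100\ka}$ for all $t\in\R$, where $C$ depends only on
$\ka$, $(\sigma_\xi)$, $(g_\xi)$, and a bound for $\norm\phi_{H^1}$.
\end{thm}

\begin{rem}
We have not optimized the range of $\ka$. It is much smaller than the range in which
local solutions are known.
\end{rem}

\begin{rem}
The dimension matters. For the quintic equation on $\T^3$, the analogue of
\eqref{L1} below loses half a derivative, which is more than our argument gains. On
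$\T^d$ with $d$ large, Lipschitz stability fails \cite{KK}. We do not settle these
cases.
\end{rem}

\subsection{Previous works}

The critical local theory on periodic domains was developed in \cite{HTT1,HTT2,KV},
the last of which relies on decoupling \cite{BD}. Ionescu and Pausader proved large
data global well-posedness in $H^1$ on $\T^3$ and $\R\times\T^3$ \cite{IP1,IP2}, and
Yue \cite{Y1} treated $\T^4$. Kwak and Kwon \cite{KK} extended the local theory to
small non-algebraic powers, and Kwak \cite{K} then obtained global well-posedness in
$H^1(\T^d)$ for $d\ge5$.

Bourgain \cite{B} solved the Wick-ordered cubic equation on $\T^2$ for supercritical
Gaussian data. Almost sure local well-posedness below the energy space is due to
Nahmod and Staffilani \cite{NS} for the quintic equation on $\T^3$, and to Yue
\cite{Y2} for \eqref{NLS}. Deng, Nahmod, and Yue \cite{DNY2} reached the
probabilistically subcritical range for odd powers. Recently, Luo \cite{L} treated
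non-algebraic powers by randomizing the bilinear estimate of \cite{KK}. The solutions
in \cite{NS,Y2,DNY2,L} are constructed on finite time intervals.

Global results for Schr\"odinger equations on tori mostly use an invariant measure,
either a Gibbs measure \cite{B,DNY1} or a fluctuation-dissipation measure \cite{Sy}.
Without one, Colliander and Oh \cite{CO} obtained global solutions for the
one-dimensional cubic equation below $L^2$, at regularities above scaling.

For energy-critical equations, B\'enyi, Oh, and Pocovnicu \cite{BOP} and Pocovnicu
\cite{P} reduced almost sure global existence to an a priori energy bound for the
nonlinear part of the solution. We follow their reduction in Section \ref{sec:GWP}.
On Euclidean spaces such bounds were proved in \cite{KMV,DLM,OOP,SSW}. For wave
equations the Duhamel formula gains a derivative, and the periodic problem is solved
as well \cite{BT,OP}. For \eqref{NLS} the energy bound was the missing step.

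\subsection{Flat waves, an almost conservation law, and proofs of the main results}

Remove the phase in \eqref{form} and write $u=z+v$, where $z=e^{it\De}z_0$. Formally,
$E(u)$ and $\norm{\nabla z}_{L^2}$ are constant. To bound $\norm{v}_{H^1}$ we must
therefore control the variation of $\sum_N\jp{v,\De z_N}$, where $z_N$ are the dyadic
pieces of $z$. Let $a$ be a bound for $\norm v_{H^1}$. The Cauchy--Schwarz inequality
bounds the $N$-th term by $N^{2\ka}a$. The critical theory would bound its variation
by $C(a)N^{-c}$, but $C(a)$ comes from a compactness argument, and no polynomial
bound for it is known. We prove instead a bound of the form $a^7N^{-c}$, without
using any Strichartz norm of the solution. For small $\ka$ the sum is then $o(a^2)$.

The first ingredient is the idea behind the bilinear estimate of \cite{KK}. Split a
high-frequency wave into frequency cubes, and pass to the Galilean frame of each
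cube. A low-frequency potential $V$ is then sheared into $V(t,x+2t\xi)$, where $\xi$
is the center of the cube. If $V$ has some regularity in time, the sheared potential
oscillates rapidly, except for the modes nearly orthogonal to $\xi$. When the wave
is spread evenly over the cubes and over space, which we call being \emph{flat}, each
mode is exceptional for only a few cubes. This gains a power of $N$. Counting over
the high frequency goes back to \cite{B}, and it was combined with the shear in
\cite{L}. Our version, Lemma \ref{lem:shear}, gives an explicit corrector that is
small in $L^\infty$ and needs only energy-level information on $V$.

The shear gives nothing when the solution concentrates at a scale near $1/N$, and we
cannot exclude such concentration quantitatively. However, it occupies few spacetime
cells. The second ingredient, Lemma \ref{lem:avoid}, replaces the random wave by a
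nearby free wave that vanishes to high order in these cells. We use the new wave as a
test function. Since the cells depend on the random data in an unknown way, the
replacement has to work for all sets of cells at once. Gaussian isoperimetry shows
that the new wave is flat up to an error that depends on the number of cells, but not
on the order of vanishing. This is what allows the two ingredients to be combined.

Section \ref{sec:prelim} fixes notation and recalls the deterministic theory. Section
\ref{sec:flat} proves the two lemmas on flat waves. Section \ref{sec:apriori} contains
the almost conservation law and the energy bound. The theorems are proved in Section
\ref{sec:GWP}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}

Implicit constants in $\les$ may depend on $\ka$ and on the constant in \eqref{data}.
When a large frequency $N$ is fixed, $B\lea B'$ means $B\les(\log N)^CB'$ with $C$
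absolute. We write $\norm\cdot_q$ for the norm of $L^q(\T^4)$,
$\jp{f,g}=\int f\bar g\,dx$, and $\cD=i\partial_t+\De$. Then
\begin{equation}\label{green}
i\tfrac{d}{dt}\jp{f,\psi}=\jp{\cD f,\psi}-\jp{f,\cD\psi}.
\end{equation}

\subsubsection*{Fourier truncations}
The \emph{spectrum} of a function is the support of its spatial Fourier transform.
The letters $K,L,M,N$ denote elements of $\{1,2,4,\dots\}$. The operator $P_{\le K}$
has symbol $\varphi(\xi/K)$, where $\varphi$ is a smooth radial cutoff equal to $1$
for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. We put $P_1=P_{\le1}$,
$P_K=P_{\le K}-P_{\le K/2}$, $u_K=P_Ku$, $u_{\le K}=P_{\le K}u$, and
$u_{>K}=u-u_{\le K}$. For a cube $Q$, $u_Q$ is the sharp Fourier restriction to $Q$.

\subsubsection*{The gauge}
Let
\[
\cN(u_1,u_2,u_3)=u_1\bar u_2u_3-\jp{u_1,u_2}u_3-\jp{u_3,u_2}u_1,\qquad
\cN(u)=\cN(u,u,u).
\]
Solutions in $C_tL^4$ to \eqref{NLS} or to
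\begin{equation}\label{wick}
\cD u=\cN(u)=(|u|^2-2\norm u_2^2)u
\end{equation}
conserve the $L^2$ norm. To see this, differentiate $\norm{u_{\le K}}_2^2$ and let
$K\to\infty$. Multiplication by $e^{2it\norm{u_0}_2^2}$ thus identifies the two
equations, and we work with \eqref{wick}.

\subsubsection*{Cells}
If $|I|\ge K^{-2}$, we divide $I$ into equal intervals of length $\sim K^{-2}$, called
\emph{slots}, and $\T^4$ into cubes of side $2\pi/K$. A \emph{$K$-cell} is the product
of a slot and a cube. If $y$ has spectrum in $\{|\xi|\le2K\}$ and $q\in\{2,4\}$, then
\begin{equation}\label{sample}
\bigg(\sum_{\text{slots}}\Big(\sum_{c\text{ in the slot}}\sup_c|y|^q\Big)^{2/q}\bigg)^{1/2}
\les K^{1+4/q}\big(\norm y_{L^2(I;L^q)}+K^{-2}\norm{\partial_ty}_{L^2(I;L^q)}\big).
\end{equation}
Indeed, on a slot we have $|y(t,x)|\les\int_{\text{slot}}(K^2|y|+|\partial_ty|)(t',x)\,dt'$.
It remains to apply the Plancherel--P\'olya inequality
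$\sum_{\text{cubes}}\sup|y(t')|^q\les K^4\norm{y(t')}_q^q$, also to $\partial_ty$, and
the Cauchy--Schwarz inequality in $t'$.

\subsection{Strichartz estimates and atomic spaces}

Here $I$ is a compact interval with $|I|\le1$. We need the endpoint estimate of Burq,
G\'erard, and Tzvetkov \cite{BGT} on intervals of length $\sim1/N$. Summing over such
intervals gives the following.

\begin{prop}[\cite{BGT}]
If $f$ has spectrum in $\{|\xi|\le2N\}$, then
\begin{equation}\label{BGT}
\norm{e^{it\De}f}_{L^2(I;L^4)}\les(1+N|I|)^{1/2}\norm f_2 .
\end{equation}
\end{prop}

The spaces $X^s$ and $Y^s$ of \cite{HTT1} have the norms
\[
\Big(\sum_\xi\jp\xi^{2s}\norm{e^{it|\xi|^2}\hat u(t,\xi)}_{U^2}^2\Big)^{1/2}
\quad\text{and}\quad
\Big(\sum_\xi\jp\xi^{2s}\norm{e^{it|\xi|^2}\hat u(t,\xi)}_{V^2}^2\Big)^{1/2},
\]
and $X^s(I)$ is the restriction space. We have
$X^s\hookrightarrow Y^s\hookrightarrow V^2_\De H^s\hookrightarrow L^\infty H^s$, and
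sharp time cutoffs are uniformly bounded on $Y^s$. Define
\[
\norm G_{*,I}=\sup\Big\{\Big|\int_I\jp{G,w}\,dt\Big|:\ \norm w_{Y^{-1}}\le1,\
w\text{ has finite spectrum}\Big\}.
\]
Note that $\norm G_{*,I}\les\norm G_{L^1(I;H^1)}$.

\begin{prop}[\cite{HTT1,BD,KV}]
For $v\in C(I;H^1)$ with $\cD v\in L^1(I;H^{-1})$ and $t_0\in I$,
\begin{equation}\label{duh}
\norm v_{X^1(I)}\les\norm{v(t_0)}_{H^1}+\norm{\cD v}_{*,I}.
\end{equation}
For $p>3$ and a cube $Q$ of side $K$,
\begin{equation}\label{cube}
\norm{w_Q}_{L^p(I\times\T^4)}\les_pK^{2-6/p}\norm{w_Q}_{Y^0}.
\end{equation}
\end{prop}

\subsection{The finite energy theory}

Put $\norm v_{S(I)}^4=\sum_KK^2\norm{v_K}_{L^4(I\times\T^4)}^4$. This quantity is
additive in $I$, and $\norm v_{S(I)}\les\norm v_{X^1(I)}$ by \eqref{cube}.

\begin{prop}[Yue \cite{Y1}; see also \cite{HTT2,IP2}]\label{prop:Yue}
\leavevmode
\begin{enumerate}
\item There is $\vartheta\in(0,1)$ such that
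\begin{equation}\label{tri}
\norm{v_1\bar v_2v_3}_{*,I}\les\sum_{j=1}^3\norm{v_j}_{X^1(I)}
\prod_{i\ne j}\norm{v_i}_{S(I)}^\vartheta\norm{v_i}_{X^1(I)}^{1-\vartheta}.
\end{equation}
\item Every datum in $H^1$ gives a global solution
$y\in C(\R;H^1)\cap X^1_{\mathrm{loc}}$ to \eqref{NLS}, which conserves mass and
energy. For each $a$ there are $\tau(a)>0$ and $C(a)<\infty$ such that
$\norm y_{X^1(I)}\le C(a)$ whenever $t_0\in I$, $|I|\le\tau(a)$, and
$\norm{y(t_0)}_{H^1}\le a$.
\end{enumerate}
\end{prop}

The concentration compactness argument in \cite{Y1} gives the uniform bound in (2)
for the $S(I)$ norm, and the local theory there converts it into a bound in $X^1(I)$.
We record the usual stability property.

\begin{lem}\label{lem:stab}
Let $v_1,v_2\in C(I;H^1)$ satisfy $\cD v_j=|v_j|^2v_j+e_j$, with
$e_j\in L^1(I;H^{-1})$ and $\norm{v_j}_{X^1(I)}\le b$. For $t_0\in I$,
\[
\norm{v_1-v_2}_{X^1(I)}+\norm{\cD(v_1-v_2)}_{*,I}
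\les_b\norm{v_1(t_0)-v_2(t_0)}_{H^1}+\norm{e_1-e_2}_{*,I}.
\]
\end{lem}

\begin{proof}
Given $c>0$, divide $I$ into $O_{b,c}(1)$ intervals $I'$ on which the $S$ norms of
$v_1$ and $v_2$ are so small that \eqref{tri} gives
$\norm{|v_1|^2v_1-|v_2|^2v_2}_{*,I'}\le c\norm{v_1-v_2}_{X^1(I')}$. For small $c$,
\eqref{duh} yields the claim on each $I'$. Iterate, add the bounds for
$\cD(v_1-v_2)$, and apply \eqref{duh} on $I$.
\end{proof}

\section{Flat waves}\label{sec:flat}

To each frequency $N$ we attach the parameters
\begin{equation}\label{par}
\de=N^{-1/100},\qquad L\sim\de^4N\ \text{ dyadic},\qquad
\ell=(\de N)^{-1},\qquad J=\lceil\de^{-13}\rceil .
\end{equation}
The last three are used only for $N\ge N_0$, where $N_0$ is a large absolute
constant. Let $\cA_N=\{N/2\le|\xi|\le2N\}$ for $N\ge2$, and $\cA_1=\{|\xi|\le2\}$.
Partition $\R^4$ into cubes of side $\de N$. In this section, $Q$ runs over the
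$O(\de^{-4})$ cubes that meet $\cA_N$, and $\xi_Q$ is the center of $Q$.

\subsection{The flat norm}

\begin{defn}
An \emph{$N$-wave} is a solution $\ze$ to $\cD\ze=0$ with spectrum in $\cA_N$. Its
\emph{flat norm} is
\[
\norm\ze_{F_N}=\norm\ze_{L^\infty_{t,x}}+\de^{-2}\max_Q\norm{\ze_Q}_{L^\infty_{t,x}}.
\]
A \emph{Gaussian $N$-wave} is an $N$-wave with
$\ze(0)=\sum_\xi a_\xi g_\xi e^{i\xi\cdot x}$, where the $a_\xi$ are deterministic and
$|a_\xi|\les N^{-2}$ uniformly in $N$. For a free solution $z$ we set
\[
\norm z_{\cF}=\sup_NN^{1-2\ka}\norm{z_N}_{F_N}.
\]
\end{defn}

From now on $z=e^{it\De}z_0$, with $z_0$ as in \eqref{data}. Both $N^{1-\ka}z_N$ and
$N^{-1-\ka}\De z_N$ are Gaussian $N$-waves.

\begin{lem}\label{lem:gauss}
A Gaussian $N$-wave satisfies $\E\norm\ze_{F_N}\les\log(2N)$. Almost surely,
$\sup_M\norm{z_{\le M}}_\cF<\infty$ and $\norm{z-z_{\le M}}_\cF\to0$ as $M\to\infty$.
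\end{lem}

\begin{proof}
At each point, $\ze$ and $\de^{-2}\ze_Q$ are centered Gaussians of variance $O(1)$.
They are trigonometric polynomials in $(t,x)$ of degree $O(N^2)$. By Bernstein's
inequality, their suprema are comparable to their maxima over a grid of $N^{O(1)}$
points. Thus $\norm\ze_{F_N}$ is comparable to the maximum of $N^{O(1)}$ Gaussians of
bounded variance, which gives the first claim. It follows that
$\sum_NN^{1-2\ka}\norm{z_N}_{F_N}$ has finite expectation. The other claims follow
because $P_{\le M}$ is uniformly bounded on $L^\infty$.
\end{proof}

\subsection{The Galilean shear}

For a function $V$ on $I\times\T^4$ with spectrum in $\{|k|\le4L\}$, put
\[
[V]=\norm V_{L^\infty L^2}+L^{-1}\norm{\partial_tV}_{L^\infty H^{-1}}.
\]
Suppose that $V$ is a product of $P_{\le L}f_1$ and $P_{\le L}f_2$, with or without
conjugations. Since $L^{4/3}\hookrightarrow H^{-1}$,
\begin{equation}\label{pot}
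[V]\les\norm{f_1}_{L^\infty L^4}\norm{f_2}_{L^\infty L^4}
+L^{-1}\sum_{i\ne j}\norm{\partial_tP_{\le L}f_i}_{L^\infty L^2}\norm{f_j}_{L^\infty L^4}.
\end{equation}
Subtracting the spatial mean does not increase $[V]$.

\begin{lem}\label{lem:shear}
Let $N\ge N_0$, $[V]\le1$, and let $\ze$ be an $N$-wave with $\norm\ze_{F_N}\le1$. Let
$G=V\bar\ze$, or let $G=V\ze$ and assume that $V$ has zero spatial mean. Then
$G=\cD\psi+\rho$, where $\psi$ and $\rho$ have spectrum in $\{N/4\le|\xi|\le4N\}$ and
\begin{equation}\label{shear}
\norm\rho_{L^\infty L^2}\les\de^{1/3},\qquad
\norm\psi_{L^\infty L^2}\les\de^{1/3}\ell,\qquad
\norm\psi_{L^\infty_{t,x}}\les\de .
\end{equation}
\end{lem}

\begin{proof}
Consider first $G=V\ze$. For each $Q$ write $V=V^r_Q+V^n_Q$, where $V^r_Q$ consists of
the modes $k$ with $|k\cdot\xi_Q|\le\de^{2/3}N|k|$. In the Galilean frame of $Q$, the
time derivative is $\partial_t+2\xi_Q\cdot\nabla$. We invert its main part on $V^n_Q$,
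defining $\theta_Q$ with mean zero by
\[
2i\xi_Q\cdot\nabla\theta_Q=V_Q^n,\qquad\text{so that}\qquad
|\hat\theta_Q(k)|\le\frac{|\hat V(k)|}{\de^{2/3}N|k|}.
\]
The same bound holds for the time derivatives. Since
$\sum_{0<|k|\le4L}|k|^{-2}\les L^2$, at each time
\[
\norm{\theta_Q}_{H^1}\les\de^{-2/3}N^{-1},\qquad
\norm{\cD\theta_Q}_2+\norm{\theta_Q}_\infty\les\de^{-2/3}L/N\sim\de^{10/3}.
\]
Set $\psi=\sum_Q\theta_Q\ze_Q$. Since $\cD\ze_Q=0$, we find
\[
\rho=\sum_Q\Big(V_Q^r\ze_Q-(\cD\theta_Q)\ze_Q
-2\nabla\theta_Q\cdot(\nabla-i\xi_Q)\ze_Q\Big).
\]
The $Q$-th summands of $\psi$ and $\rho$ have spectrum within distance $4L\le\de N$ of
$Q$, so both sums are almost orthogonal in $L^2$. We have
$\norm{\ze_Q}_\infty\le\de^2$, and
$\norm{(\nabla-i\xi_Q)\ze_Q}_\infty\les\de^3N$ by Bernstein's inequality.

For fixed $k\ne0$, the condition $|k\cdot\xi_Q|\le\de^{2/3}N|k|$ places $\xi_Q$ in a
slab of width $2\de^{2/3}N$. It therefore holds for $O(\de^{2/3-4})$ cubes, and
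$\sum_Q\norm{V_Q^r}_2^2\les\de^{2/3-4}$. Consequently
\[
\norm\rho_2^2\les\de^4\cdot\de^{2/3-4}
+\de^{-4}\big(\de^{10/3+2}+\de^{-2/3+3}\big)^2\les\de^{2/3}.
\]
Likewise $\norm\psi_2\les\de^{-2/3}N^{-1}=\de^{1/3}\ell$. The triangle inequality gives
$\norm\psi_\infty\les\de^{-4}\de^{10/3}\de^2\le\de$.

For $G=V\bar\ze$, take $\psi=\frac12V\De^{-1}\bar\ze$. As $\cD\bar\ze=2\De\bar\ze$,
\[
\rho=-\tfrac12(\cD V)\De^{-1}\bar\ze-\nabla V\cdot\nabla\De^{-1}\bar\ze .
\]
Using $\norm{\cD V}_2+\norm V_\infty\les L^2$ and $\norm{\nabla V}_2\les L$, we obtain
$\norm\rho_2\les L/N$, $\norm\psi_2\les N^{-2}$, and $\norm\psi_\infty\les L^2/N^2$.
These bounds are stronger than \eqref{shear}.
\end{proof}

\subsection{Waves that avoid a set}

All $N$-waves are $2\pi$-periodic in time. Let $\Gamma_N$ be the grid of $N^6$ points
in $(\R/2\pi\Z)\times\T^4$ with spacing $2\pi N^{-2}$ in $t$ and $2\pi N^{-1}$ in $x$.
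We use the distance
\[
d_N\big((t,x),(t',x')\big)=N^2|t-t'|+N|x-x'|.
\]

\begin{lem}\label{lem:avoid}
For each $N$, let $\ze=\ze^{(N)}$ be a Gaussian $N$-wave. Almost surely, for all large
$N$ and \emph{every} nonempty set $\cP\subset\Gamma_N$, there are $N$-waves $\ze'$ and
$\ze''$ such that $\tilde\ze=\ze'+\ze''$ satisfies
\begin{gather}
|\tilde\ze(t,x)|\le N^{-100}\quad\text{if }d_N((t,x),\cP)\le J/100,\label{av1}\\
\norm{\ze'}_{F_N}\lea1,\qquad
\norm{\ze''}_2\lea N^{-2}|\cP|^{1/2},\qquad
\norm{\ze-\tilde\ze}_2\lea N^{-2}J^{5/2}|\cP|^{1/2}.\label{av2}
\end{gather}
The implicit constants are deterministic.
\end{lem}

\begin{proof}
Write $\ze=\Theta g$. Here $g=(g_\xi)_{\xi\in\cA_N}$, and $\Theta$ is a linear map into
the $N$-waves with $\norm{\Theta h}_2\les N^{-2}|h|$.

Fix $\cP$ and let $n=|\cP|$. Let $H$ be the space of vectors $h$ for which all
$(t,x)$-derivatives of $\Theta h$ of order less than $J$ vanish on $\cP$. Its
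codimension is at most $J^5n$. Decompose $g=g^0+g^\perp$ with $g^0\in H$ and
$g^\perp\perp H$. These are independent standard Gaussian vectors in $H$ and
$H^\perp$. By Jensen's inequality and Lemma \ref{lem:gauss},
\[
\E\norm{\Theta g^0}_{F_N}\le\E\norm{\Theta g}_{F_N}\le C\log N .
\]
Hence $\mathcal K=\{h\in H:\norm{\Theta h}_{F_N}\le2C\log N\}$ has Gaussian measure at
least $1/2$ in $H$. The Gaussian isoperimetric inequality \cite{Bo} gives
\[
\mathbb P\big(\operatorname{dist}(g^0,\mathcal K)>r\big)\le e^{-r^2/2},\qquad
\mathbb P\big(|g^\perp|>(2J^5n)^{1/2}+r\big)\le e^{-r^2/2}.
\]
Take $r=n^{1/2}\log N$. There are at most $N^{6n}$ sets of size $n$, and
\[
\sum_{N\ge N_0}\sum_{n\ge1}N^{6n}e^{-n(\log N)^2/2}<\infty .
\]
By the Borel--Cantelli lemma, almost surely neither event occurs for any $\cP$ once
$N$ is large.

Choose $h\in\mathcal K$ with $|g^0-h|\le r$, and put $\ze'=\Theta h$ and
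$\ze''=\Theta(g^0-h)$. Then $\tilde\ze=\Theta g^0$ and $\ze-\tilde\ze=\Theta g^\perp$,
so \eqref{av2} holds. Since $n\le N^6$, the Fourier coefficients of $\tilde\ze$ have
$\ell^1$ norm $O(N^4)$. At a point within distance $J/100$ of $\cP$, Taylor's formula
gives
\[
|\tilde\ze|\les N^4\frac{(4J/100)^J}{J!}\le N^42^{-J}.
\]
As $J\ge N^{13/100}$, this proves \eqref{av1}.
\end{proof}

\section{The a priori bound}\label{sec:apriori}

In the rest of the paper we fix a realization of $(g_\xi)$ for which the conclusions
of Lemma \ref{lem:gauss} hold, and those of Lemma \ref{lem:avoid} hold for
\[
\ze=\ze^{(N)}=N^{-1-\ka}\De z_N
\]
and all $N\ge N_1$, where $N_1\ge N_0$. Everything that follows is deterministic.

\subsection{Almost conservation of correlations}

\begin{prop}\label{prop:main}
Let $N\ge N_1$ and $T,A\ge1$. Let $u\in C([-T,T];L^4)$ be any solution to \eqref{wick}
such that
\begin{equation}\label{hyp}
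\norm{u(t)}_4+\max_{K\le N^2}K\norm{u_{>K}(t)}_2\le A\qquad\text{for }|t|\le T .
\end{equation}
Then, for $|t|\le T$,
\begin{equation}\label{main}
N\big|\jp{u(t),\ze(t)}-\jp{u(0),\ze(0)}\big|\les A^7TN^{-1/400}.
\end{equation}
\end{prop}

\begin{proof}
Fix an interval $I\subset[-T,T]$ of length $\ell$, and $t_0<t_1$ in $I$. We claim that
\begin{equation}\label{claim}
N\Big|\jp{u,\ze}\big|_{t_0}^{t_1}\Big|\lea A^7\de^{1/3}\ell .
\end{equation}
Since $\de^{1/3}=N^{-1/300}$, summing \eqref{claim} over $O(T/\ell)$ intervals gives
\eqref{main}.

By \eqref{hyp}, Bernstein's inequality, and the equation, for $K\le N^2$ we have
\begin{equation}\label{basic}
\norm{u_K}_2\les AK^{-1},\qquad
\norm{u_K}_\infty+\norm{u_{\le K}}_\infty\les AK,\qquad
\norm{\partial_tu_K}_2\les A^3K .
\end{equation}
For the last bound we used $\norm{P_K(|u|^2u)}_2\les K\norm u_4^3$.

\medskip
(1) \emph{Decomposition of the nonlinearity}

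Let $f=Nu_{>N/64}$, so that $\norm f_2\les A$. Let $\psi$ have spectrum in
$\{N/4\le|\xi|\le4N\}$. Then $\psi$ is orthogonal to $u_{\le N/64}$ and to
$|u_{\le N/64}|^2u_{\le N/64}$. H\"older's inequality therefore gives
\begin{equation}\label{L1}
N\jp{u,\psi}=\jp{f,\psi},\qquad
N|\jp{\cN(u),\psi}|\les\norm u_4^2\norm f_2\norm\psi_\infty\les A^3\norm\psi_\infty .
\end{equation}
We need a finer description. Put
\[
V=2\big(|u_{\le L}|^2-\norm{u_{\le L}}_2^2\big),\qquad W=(u_{\le L})^2 .
\]
Expand $|u_{\le N^2}|^2u_{\le N^2}$ into products of three dyadic pieces, and denote the
frequencies of each product in increasing order by $K_1\le K_2\le K_3$. The products
with $K_3\le N/64$ are orthogonal to $\psi$. Those with $K_3>N/64$ and $K_2\le L$ form
the linearization of the cubic term at $u_{\le L}$. Thus
\begin{equation}\label{dec}
N\jp{\cN(u),\psi}=\jp{Vf+W\bar f+R,\psi},\qquad
R=R_0+N\sum_{K_2>L,\ K_3>N/64}u_{K_1}^*u_{K_2}^*u_{K_3}^* .
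\end{equation}
Here $u^*$ stands for $u$ or $\bar u$, and the sum has $O(\log^3N)$ terms. The function
$R_0$ collects the terms containing $u_{>N^2}$ and the term
$-2(\norm u_2^2-\norm{u_{\le L}}_2^2)f$. By \eqref{hyp},
$\norm{R_0}_1\les A^3/L\le A^3\de^2$. By \eqref{basic}, each term in the sum satisfies
\begin{equation}\label{term}
N\norm{u_{K_1}u_{K_2}u_{K_3}}_1\les\frac{A^3NK_1}{K_2K_3}\les A^3\frac{K_1}{K_2}.
\end{equation}
In particular, $\norm R_1\lea A^3$.

\medskip
(2) \emph{The concentration set}

Define
\[
\Sigma_1=\bigcup_{\de^2L\le K\le N^2}
\big\{(t,x)\in I\times\T^4:\ |u_K(t,x)|>\de^2K^2/N\big\}.
\]
We claim that
\begin{equation}\label{off}
\sup_{t\in I}\norm{R\chi_{\Sigma_1^c}(t)}_1\lea A^3\de^2 .
\end{equation}
For a term with $K_1<\de^2L$, this follows from \eqref{term} because $K_2>L$. For a term
with $K_1\ge\de^2L$, the $L^1$ norm outside $\Sigma_1$ is
$\les\de^2K_1^2\cdot A^2/(K_2K_3)\le A^2\de^2$.

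Next we cover $\Sigma_1$. For each $K$ in its definition, \eqref{sample} with $q=2$ and
\eqref{basic} give
\[
\sum_{K\text{-cells }c}\sup_c|u_K|^2\les A^6K^4\ell .
\]
Hence $|u_K|$ exceeds $\de^2K^2/N$ in at most $O(A^6\ell N^2\de^{-4})$ of the $K$-cells.
Call these cells \emph{bad}.

For an $N$-cell $c$, let $m_c=\int_{c\setminus\Sigma_1}|R|\,dxdt$. Call $c$ \emph{heavy}
if $m_c>A^3\de^6N^{-2}$. By \eqref{off}, the number of heavy cells is
$\lea\ell N^2\de^{-4}$.

Let $\Sigma$ be the union of all bad and all heavy cells, so that
$\Sigma\supset\Sigma_1$. All these cells have $d_N$-diameter $O(\de^{-12})$, because
$\de^2L\sim\de^6N$. Choosing a nearest grid point for each of them, and an arbitrary
grid point if there are none, we obtain a nonempty set $\cP\subset\Gamma_N$ with
\[
|\cP|\lea A^6\ell N^2\de^{-4},\qquad
d_N(\cdot,\cP)\le J/100\ \text{ on }\Sigma .
\]

\medskip
(3) \emph{The test function}

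Let $\tilde\ze=\ze'+\ze''$ be given by Lemma \ref{lem:avoid} for this $\cP$. Then
$|\tilde\ze|\le N^{-100}$ on $\Sigma$, and $\norm{\ze'}_{F_N}\lea1$. By \eqref{av2} and
\eqref{par},
\[
\norm{\ze-\tilde\ze}_2\lea A^3N^{-3/2}\de^{-35}\le A^3N^{-1}=A^3\de\ell .
\]
By the first identity in \eqref{L1}, replacing $\ze$ by $\tilde\ze$ in \eqref{claim}
causes an error $\lea A^4\de\ell$. Moreover
$\norm{\ze''}_2\lea A^3\ell^{1/2}N^{-1}\de^{-2}$. Applying \eqref{BGT} with
$N|I|=\de^{-1}$, we get
\begin{equation}\label{z2}
\norm{\ze''}_{L^2(I;L^4)}+N^{-2}\norm{\partial_t\ze''}_{L^2(I;L^4)}
\lea A^3\ell^{1/2}N^{-1}\de^{-5/2}.
\end{equation}
Since $\cD\tilde\ze=0$, \eqref{green} and \eqref{dec} yield
\begin{align*}
iN\jp{u,\tilde\ze}\big|_{t_0}^{t_1}
&=\int_{t_0}^{t_1}\jp{R,\tilde\ze}\,dt
+\int_{t_0}^{t_1}\jp{Vf+W\bar f,\ze''}\,dt
+\int_{t_0}^{t_1}\jp{Vf+W\bar f,\ze'}\,dt\\
&=\mathrm{I}+\mathrm{II}+\mathrm{III}.
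\end{align*}

\medskip
(4) \emph{Estimate of $\mathrm I$}

The contribution of $\Sigma$ is $\lea A^3N^{-100}\ell$. Outside $\Sigma$, we split
$\tilde\ze=\ze'+\ze''$. By \eqref{off}, the contribution of $\ze'$ is
$\lea A^3\de^2\ell$. That of $\ze''$ is at most $\sum m_c\sup_c|\ze''|$, summed over the
$N$-cells that are not heavy.

Within one slot, these cells satisfy $m_c\le A^3\de^6N^{-2}$ and, by \eqref{off},
$\sum m_c\lea A^3\de^2N^{-2}$. Hence
\[
\Big(\sum_{c\text{ in the slot}}m_c^{4/3}\Big)^{3/4}
\le(\max m_c)^{1/4}\Big(\sum m_c\Big)^{3/4}\lea A^3\de^3N^{-2}.
\]
There are $O(\ell N^2)$ slots. We use H\"older's inequality within each slot, the
Cauchy--Schwarz inequality over the slots, \eqref{sample} with $q=4$, and \eqref{z2}:
\[
\sum m_c\sup_c|\ze''|
\lea A^3\de^3N^{-2}\cdot(\ell N^2)^{1/2}\cdot N^2\cdot A^3\ell^{1/2}N^{-1}\de^{-5/2}
=A^6\de^{1/2}\ell .
\]
Therefore $|\mathrm I|\lea A^6\de^{1/2}\ell$.

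\medskip
(5) \emph{Estimate of $\mathrm{II}$}

We have $\norm V_4+\norm W_4\les\norm{u_{\le L}}_\infty\norm{u}_4\les A^2L$, so
$\norm{Vf+W\bar f}_{4/3}\les A^3L$. By \eqref{z2},
\[
|\mathrm{II}|\lea\ell^{1/2}A^3L\cdot A^3\ell^{1/2}N^{-1}\de^{-5/2}\sim A^6\de^{3/2}\ell .
\]

\medskip
(6) \emph{Estimate of $\mathrm{III}$}

Since $V$ is real,
\[
\jp{Vf+W\bar f,\ze'}=\jp{f,V\ze'}+\overline{\jp{f,W\overline{\ze'}}}.
\]
By \eqref{pot} and \eqref{basic}, $[V]+[W]\les A^4$, and $V$ has zero spatial mean.
Lemma \ref{lem:shear} thus writes each of $G=V\ze'$ and $G=W\overline{\ze'}$ as
$\cD\psi+\rho$, with the bounds \eqref{shear} multiplied by a factor $\lea A^4$. By
\eqref{L1} and \eqref{green},
\[
\int_{t_0}^{t_1}\jp{f,G}\,dt
=\int_{t_0}^{t_1}\Big(\jp{f,\rho}+N\jp{\cN(u),\psi}\Big)dt
-i\jp{f,\psi}\big|_{t_0}^{t_1}.
\]
Using the second estimate in \eqref{L1}, we conclude that
\[
|\mathrm{III}|\lea A^4\big(A\de^{1/3}\ell+A^3\de\ell+A\de^{1/3}\ell\big)
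\les A^7\de^{1/3}\ell .
\]
Steps (3)--(6) prove \eqref{claim}.
\end{proof}

\subsection{The energy bound}

Let $u^M$ be the global solution to \eqref{wick} with the $H^1$ datum
$\phi+P_{\le M}z_0$, given by Proposition \ref{prop:Yue}. Put $v^M=u^M-z_{\le M}$. From
here on, implicit constants may also depend on the fixed realization and on a bound
for $\norm\phi_{H^1}$, but not on $M$.

\begin{prop}\label{prop:energy}
For $T\ge1$ we have $\sup_M\sup_{|t|\le T}\norm{v^M(t)}_{H^1}\les T^{1100\ka}$.
\end{prop}

\begin{proof}
Let $a=1+\sup_{|t|\le T}\norm{v^M(t)}_{H^1}$, which is finite. Lemma \ref{lem:gauss}
gives
\[
\norm{z_{\le M}}_{L^\infty_{t,x}}\les1,\qquad
\norm{P_{>K}z_{\le M}}_2\les K^{-1+2\ka}.
\]
In particular $\norm{u^M(0)}_4\les1$, and $\norm{v^M(t)}_2\les1$ by mass conservation.
The quantities $E(u^M)$ and $\norm{\nabla z_{\le M}}_2$ are constant in time. Their
combination
\[
E(u^M)-\tfrac12\norm{\nabla z_{\le M}}_2^2
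=\tfrac12\norm{\nabla v^M}_2^2+\tfrac14\norm{u^M}_4^4
-\sum_{N\le M}\operatorname{Re}\jp{v^M,\De z_N}
\]
is therefore constant as well. The quartic term is nonnegative, so
\[
a^2\les1+\sum_{N\le M}\gamma_N,\qquad
\gamma_N=\sup_{|t|\le T}\Big|\jp{v^M,\De z_N}\big|_0^t\Big| .
\]
The Cauchy--Schwarz inequality gives $\gamma_N\les aN^{2\ka}$.

Since $\jp{z_{\le M},\De z_N}$ is constant, we may replace $v^M$ by $u^M$ in
$\gamma_N$. The solution $u^M$ satisfies \eqref{hyp} with $A\sim aN^{4\ka}$. As
$\De z_N=N^{1+\ka}\ze$, Proposition \ref{prop:main} gives, for $N\ge N_1$,
\[
\gamma_N\les a^7TN^{29\ka-1/400}\le a^7TN^{-1/500}.
\]
We use the first bound for $N\le N_1(a^7T)^{500}$ and the second for larger $N$. This
yields
\[
a^2\les1+a\,(a^7T)^{1000\ka}\les a^{1.07}\,T^{1000\ka}.
\]
Hence $a\les T^{1000\ka/0.93}\le T^{1100\ka}$.
\end{proof}

\section{Global well-posedness of \eqref{NLS}}\label{sec:GWP}

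It remains to pass to the limit $M\to\infty$. Estimates of the kind needed here are
known from \cite{NS,Y2,L}. For our small $\ka$ they follow quickly from Lemma
\ref{lem:shear}, so we include a proof. All intervals in this section have length at
most $1$.

\subsection{Nonlinear estimates}

Put $\norm v_{\cX(I)}=\norm v_{X^1(I)}+\norm{\partial_tv}_{L^\infty(I;H^{-1})}$.

\begin{lem}\label{lem:tri}
Suppose that each of $u_1,u_2,u_3$ either satisfies $\norm{u_j}_{\cX(I)}\le1$ or is a
free solution with $\norm{u_j}_\cF\le1$. Suppose that at least one is of the second
kind. Then
\[
\norm{\cN(u_1,u_2,u_3)}_{*,I}\les|I|^{3/8}.
\]
\end{lem}

\begin{proof}
By Bernstein's inequality and \eqref{cube}, functions of both kinds satisfy
\begin{equation}\label{both}
\begin{gathered}
\norm{u_j}_{L^\infty L^4}\les1,\qquad
\norm{P_Ku_j}_{L^\infty L^2}+K^{-2}\norm{\partial_tP_Ku_j}_{L^\infty L^2}\les K^{-1+2\ka},\\
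\norm{P_Ku_j}_{L^\infty L^{8/3}}+\norm{P_Ku_j}_{L^4_{t,x}}\les K^{-1/2}.
\end{gathered}
\end{equation}
By telescoping, $\cN(u_1,u_2,u_3)$ is a sum over $N$ and $j\in\{1,2,3\}$ of terms whose
$j$-th argument is $P_Nu_j$. The other two arguments, called $y$ and $y'$, are the
truncations of the remaining functions by $P_{\le N}$ or $P_{\le N/2}$.

The parts in which $P_Nu_j$ lies inside an inner product have $H^1$ norm
$O(N^{-1+4\ka})$. Together they contribute $O(|I|)$. We are left with
\[
G_N=\big(y\overline{y'}-\jp{y,y'}\big)P_Nu_j\quad(j=1,3),\qquad
G_N=yy'\,\overline{P_Nu_2}\quad(j=2).
\]
Fix $j$. Let $\norm w_{Y^{-1}}\le1$, and let $w^N$ be the sharp Fourier restriction of
$w$ to $\{|\xi|\le6N\}$. Then $\jp{G_N,w}=\jp{G_N,w^N}$ and
$\sum_NN^{-2}\norm{w^N}_{Y^0}^2\les1$.

\medskip
(i) \emph{$u_j$ is of the first kind.}
By almost orthogonality, the sum of the terms $\jp{y,y'}P_Nu_j$ is bounded in
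$L^\infty H^1$. One of $y,y'$ is of the second kind, so \eqref{both} gives
\[
\norm{y_Ky'_{K'}}_{L^{8/3}_{t,x}}\les|I|^{3/8}(KK')^{-1/2}.
\]
Decompose $P_Nu_j$ and $w^N$ into frequency cubes of side $\max(K,K')$. Each cube
interacts with $O(1)$ others. By H\"older's inequality, \eqref{cube} with $p=16/5$, and
the Cauchy--Schwarz inequality over the cubes, the contribution of $(K,K')$ to
$\int_I\jp{G_N,w}dt$ is
\[
\les|I|^{3/8}\max(K,K')^{1/4}(KK')^{-1/2}\norm{P_Nu_j}_{Y^0}\norm{w^N}_{Y^0}.
\]
The sum over $K,K'$, and $N$ is $O(|I|^{3/8})$.

\medskip
(ii) \emph{$u_j$ is of the second kind.}
Now $P_Nu_j$ is an $N$-wave of flat norm at most $N^{-1+2\ka}$. H\"older's inequality
gives $\norm{G_N}_{L^1H^1}\les|I|N^{2\ka}$. We claim that also
\begin{equation}\label{GN}
\norm{G_N}_{*,I}\les N^{-1/400}.
\end{equation}
The geometric mean of the two bounds is summable in $N$, with sum $O(|I|^{1/2})$. So
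\eqref{GN} will finish the proof.

We may assume $N\ge N_0$. By \eqref{both}, replacing $y,y'$ by $y_{\le L},y'_{\le L}$
changes $G_N$ by $O(N^{2\ka}L^{-1/2})$ in $L^1H^1$. After this replacement, $G_N$ has
one of the forms in Lemma \ref{lem:shear}, with $[V]\les N^{2\ka}$ by \eqref{pot}. Hence
\[
G_N=N^{-1+4\ka}(\cD\psi+\rho),
\]
where $\psi$ and $\rho$ obey \eqref{shear}, and $\norm{\cD\psi}_{L^\infty L^2}\les1$.

Divide $I$ into $n=\lceil N^{1/2}\rceil$ equal intervals $I_m$. Let $w_m$ be the free
solution that equals $w^N$ at the left endpoint of $I_m$. The embedding
$Y^0\hookrightarrow V^2_\De L^2$ gives
\[
\sum_m\sup_{I_m}\norm{w^N-w_m}_2^2\les\norm{w^N}_{Y^0}^2\les N^2 .
\]
By \eqref{green}, $\int_{I_m}\jp{\cD\psi,w_m}dt$ reduces to boundary terms. Therefore
\[
\Big|\int_I\jp{\cD\psi+\rho,w^N}\,dt\Big|
\les N\big(n\de^{1/3}\ell+n^{-1/2}+\de^{1/3}\big)\les N^{1-1/300}.
\]
Since $4\ka-1/300<-1/400$, this proves \eqref{GN}.
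\end{proof}

If $\tilde z$ is a free solution, then $\tilde z+v$ solves \eqref{wick} exactly when
\begin{equation}\label{veq}
\cD v=|v|^2v+e(v,\tilde z),\qquad
e(v,\tilde z)=\cN(v+\tilde z)-\cN(v)-2\norm v_2^2v .
\end{equation}

\begin{cor}\label{cor:diff}
For $j=1,2$, let $v_j\in C(I;H^1)$ solve \eqref{veq} with $\tilde z=\tilde z_j$. Assume
$\norm{v_j}_{X^1(I)}\le b$ and $\norm{\tilde z_j}_\cF\le b$. Then
\begin{equation}\label{esmall}
\norm{e(v_j,\tilde z_j)}_{*,I}\les_b|I|^{3/8}.
\end{equation}
If $|I|$ is small in terms of $b$, then for $t_0\in I$,
\begin{equation}\label{diff}
\norm{v_1-v_2}_{X^1(I)}\les_b\norm{v_1(t_0)-v_2(t_0)}_{H^1}
+\norm{\tilde z_1-\tilde z_2}_\cF .
\end{equation}
\end{cor}

\begin{proof}
Let $D=\norm{v_1-v_2}_{X^1(I)}+\norm{\tilde z_1-\tilde z_2}_\cF$. The $L^\infty L^4$ norm
is controlled by each of the norms of $X^1$ and $\cF$, and
$L^{4/3}\hookrightarrow H^{-1}$. The equation therefore gives
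$\norm{v_j}_{\cX(I)}\les_b1$ and $\norm{v_1-v_2}_{\cX(I)}\les_bD$.

Each term in the trilinear expansion of $\cN(v+\tilde z)-\cN(v)$ contains $\tilde z$,
so Lemma \ref{lem:tri} applies to it. The term $2\norm v_2^2v$ is estimated in
$L^1H^1$. This proves \eqref{esmall}, and also
\[
\norm{e(v_1,\tilde z_1)-e(v_2,\tilde z_2)}_{*,I}\les_b|I|^{3/8}D .
\]
Lemma \ref{lem:stab} now gives \eqref{diff} for small $|I|$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:GWP} and \ref{thm:growth}}

Fix $T\ge1$. By Proposition \ref{prop:energy}, there is $a$ such that
$\norm{v^M(t)}_{H^1}\le a$ for all $M$ and $|t|\le T$.

\medskip
\emph{Uniform spacetime bounds}

We show that there are $\tau>0$ and $b<\infty$, independent of $M$, such that
\begin{equation}\label{unif}
\norm{v^M}_{X^1(I)}\le b\qquad\text{for all }I\subset[-T,T]\text{ with }|I|\le\tau .
\end{equation}
Let $I=[t_0,t_1]$ with $|I|\le\tau\le\tau(a)$, and let $y$ solve \eqref{NLS} with
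$y(t_0)=v^M(t_0)$. By Proposition \ref{prop:Yue}, $\norm y_{X^1(I)}\le C(a)$. Put
\[
B(t)=\norm{\cD(v^M-y)}_{*,[t_0,t]},\qquad t\in I .
\]
We have $|B(t)-B(t')|\le\norm{\cD(u^M-y)}_{*,[t,t']}$ for $t<t'$. For fixed $M$, the
right side tends to zero with $t'-t$, by \eqref{tri} applied to $u^M$ and $y$. So $B$ is
continuous, and $B(t_0)=0$.

If $B(t)\le1$, then \eqref{duh} gives $\norm{v^M}_{X^1([t_0,t])}\le b$, with $b$ depending
only on $a$. We enlarge $b$ so that $b\ge C(a)$ and
$b\ge\sup_M\norm{z_{\le M}}_\cF$. Lemma \ref{lem:stab} and \eqref{esmall} then give
$B(t)\les_b\tau^{3/8}$, which is at most $1/2$ for small $\tau$. By continuity, $B\le1$
on $I$. This proves \eqref{unif}.

\medskip
\emph{Construction}

Decrease $\tau$ so that \eqref{diff} applies. All the $v^M$ equal $\phi$ at time $0$.
Iterating \eqref{diff} over $O(T/\tau)$ intervals, we obtain
\[
\norm{v^M-v^{M'}}_{X^1(I)}\les_T\norm{z_{\le M}-z_{\le M'}}_\cF
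\]
for every $I$ as in \eqref{unif}. By Lemma \ref{lem:gauss}, and since $T$ is arbitrary,
$v^M$ converges locally in time to some $v\in C(\R;H^1)\cap X^1_{\mathrm{loc}}$. Then
$u^M\to z+v$ in $C([-T,T];L^4)$, so $z+v$ solves \eqref{wick} with datum $u_0$.

The convergence also holds in $C([-T,T];H^s)$ for $s<1-\ka$, since almost surely $z_0$
belongs to all these spaces. The masses of $u^M$ converge as well. Undoing the gauge,
we obtain the solution \eqref{form} and the approximation statement of Theorem
\ref{thm:GWP}. Letting $M\to\infty$ in Proposition \ref{prop:energy} proves Theorem
\ref{thm:growth}.

\medskip
\emph{Uniqueness}

Two solutions of the form \eqref{form} give two solutions $v_1,v_2$ to \eqref{veq}, with
$\tilde z=z$ and the same datum. On $[-T,T]$ their local $X^1$ norms have a common
bound. Applying \eqref{diff} on consecutive short intervals gives $v_1=v_2$.

\medskip
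\emph{Continuous dependence}

The constants $a$, $b$, and $\tau$ are uniform for $\phi$ in a bounded subset of $H^1$,
and \eqref{unif} passes to the limit. Iterating \eqref{diff} once more shows that
$\phi\mapsto v$ is Lipschitz on such a subset, with values in $C([-T,T];H^1)$ and in
each $X^1(I)$. This completes the proof. \qed

\section*{Appendix}

The table lists the scales attached to a frequency $N$ in Sections \ref{sec:flat} and
\ref{sec:apriori}.

\medskip
\begin{center}
\begin{tabular}{|c|l|}
\hline
Parameter & Role\\
\hline\hline
$\de=N^{-1/100}$ & relative size of the frequency cubes\\
\hline
$\de^{2/3}$ & angular width of the resonant modes in Lemma \ref{lem:shear}\\
\hline
$L\sim\de^4N$ & frequency cutoff for the potentials\\
\hline
$\de^2L$ & lowest frequency at which concentration is recorded\\
\hline
$\ell=(\de N)^{-1}$ & time step in \eqref{claim}\\
\hline
$J=\lceil\de^{-13}\rceil$ & order of vanishing in Lemma \ref{lem:avoid}\\
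\hline
\end{tabular}
\end{center}

\end{document}
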